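\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand\Eb{\mathbb{E}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Gb{\mathbb{G}}
\newcommand\Bc{\mathcal{B}}
\newcommand\Pc{\mathcal{P}}
\newcommand\Tc{\mathcal{T}}
\newcommand\Oc{\mathcal{O}}
\newcommand\al{\alpha}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\alstar{\alpha^{\star}}
\newcommand\alfm{\alpha^{\mathrm{FM}}}
\newcommand\alrsb{\alpha^{\mathrm{1RSB}}}
\newcommand\zv{z_{\mathrm v}}
\newcommand\ze{z_{\mathrm e}}
\newcommand\hh{\mathsf{h}}
\newcommand\bx{\mathbf{x}}
\newcommand\be{\mathbf{e}}
\newcommand\bs{\mathbf{s}}
\newcommand\Qh{\hat{Q}}

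\title[The independence ratio for degrees at least 300]{The independence ratio of random regular graphs\\ of degree at least 300}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The limiting independence ratio of random $d$-regular graphs is conjectured to equal the one-step replica symmetry breaking bound whenever $d\ge 20$. Ding, Sly and Sun proved this above an unspecified threshold. For concrete degrees, the best lower bounds, due to Gerencs\'er and Harangi, stay below the conjectured value. We determine the ratio exactly for every $d\ge 300$.

In place of a second moment computation, we plant a frozen configuration and bound its entropy given the graph. This gives a necessary and sufficient condition for the conjectured formula, in the form of one inequality for probability measures on $[0,1]$. We prove the inequality for $d\ge300$. For $20\le d<300$ it remains open.
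\end{abstract}

\maketitle

\section{Introduction}

Let $\Gb_{N,d}$ be drawn uniformly from the simple $d$-regular graphs on $N$ labelled vertices. Bayati, Gamarnik and Tetali \cite{BGT} proved that its independence ratio has a limit in probability, which we denote by $\alstar_d$. Bollob\'as \cite{Bol} bounded $\alstar_d$ from above by the first moment threshold $\alfm_d$, and Frieze and {\L}uczak \cite{FL} showed that the two differ by $o(1/d)$.

Interpolation gives a better upper bound. For $\la>1$ and $q\in[0,1]$ put
\begin{gather*}
p=1-q,\qquad t=\la-1,\qquad \zeta=1-1/\la,\\
\zv=1+tp^d,\qquad \ze=1-\zeta q^2,\qquad \Phi=\log \zv-\frac d2\log \ze .
\end{gather*}
The one-step replica symmetry breaking (1-RSB) bound \cite{LO,Har} reads
\begin{equation}\label{eq:1rsb}
\alstar_d\le\alrsb_d:=\inf_{\la,q}\frac{\Phi}{\log\la}.
\end{equation}
Barbier, Krzakala, Zdeborov\'a and Zhang \cite{BKZZ} conjectured equality for all $d\ge20$. For $d\le19$ the inequality is strict \cite{Har}. Ding, Sly and Sun \cite{DSS} proved equality for $d\ge d_0$, but did not determine $d_0$.

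For a given degree $d\ge10$, the best lower bounds we know of come from the boosted second moment method of Gerencs\'er and Harangi \cite{GH}. Besides numerical bounds, they proved for every $d\ge3$ that
\begin{equation}\label{eq:GH}
\alstar_d\ge\alfm_d-\frac{4\sqrt2}{e}\,\frac{(\log d)^{1/2}}{d^{3/2}} .
\end{equation}

\subsection{Our results}

\begin{theorem}\label{thm:main}
For every $d\ge300$ we have $\alstar_d=\alrsb_d$.
\end{theorem}

Table~\ref{tab:values} lists some of the values that are now determined. We also obtain a version of \eqref{eq:GH} whose error term has the true order of magnitude, found in \cite{DSS}.

\begin{corollary}\label{cor:fm}
For every $d\ge300$ we have $\alstar_d\ge\alfm_d-\frac34\big(\frac{\log d}{d}\big)^2$.
\end{corollary}

\begin{table}[ht]
\centering
\begin{tabular}{c||c|c|c|c}
degree & $500$ & $1000$ & $2000$ & $5000$\\ \hline
previous lower bound & $0.019005$ & $0.010771$ & $0.006014$ & $0.002736$\\
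$\alstar_d=\alrsb_d$ & $0.019307$ & $0.010890$ & $0.006061$ & $0.002750$
\end{tabular}
\medskip
\caption{The decimals are quoted from \cite{GH}, where the last row appears as an upper bound.}
\label{tab:values}
\end{table}

Theorem~\ref{thm:main} follows from a criterion that does not need $d$ to be large. From now on $\la$ is the following increasing function of $q\in(0,1)$, and we only consider $q$ with $\la>1$:
\[
k=d-1,\qquad \rho=\frac qp,\qquad \la=\rho\,(p^{-k}-1),\qquad
\al(q)=\frac{\la p^d}{\zv}+\frac d2\,\frac{q^2}{\la\ze}.
\]
We call $q$ \emph{critical} if $\Phi=\al(q)\log\la$, and \emph{stable} if $k^2\rho^2<\la$. The prediction of \cite{BKZZ} is the value $\al(q)$ at a critical $q$. The number $20$ is the degree from which they found this $q$ to be stable.

Let $\Pc_q$ be the set of probability measures on $[0,1]$ with mean $q$, and write $\psi(z)=z\log z$. For $\eta\in\Pc_q$ take independent $Q_i$ with law $\eta$, and set
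\[
\Bc(\eta)=\frac1{\zv}\,\Eb\,\psi\Big(1+t\prod_{i=1}^d(1-Q_i)\Big)-\frac d{2\ze}\,\Eb\,\psi(1-\zeta Q_1Q_2).
\]
At the point mass $\delta_q$ this equals $\Phi$, and at the Bernoulli law it equals $\al(q)\log\la$.

\begin{theorem}\label{thm:crit}
Let $d\ge3$ and let $q$ be critical and stable. Then $\alstar_d=\al(q)$ if and only if
\begin{equation}\label{eq:cond}
\Bc(\eta)\le\Phi\quad\text{for every }\eta\in\Pc_q .
\end{equation}
In that case $\alstar_d=\alrsb_d$.
\end{theorem}

Thus the conjecture of \cite{BKZZ} comes down to \eqref{eq:cond}. Our estimates do not establish \eqref{eq:cond} for $20\le d<300$, and we claim no new bound in that range.

\subsection{Method and related work}
Like \cite{DSS}, we encode clusters of independent sets by frozen configurations. We do not count pairs of them, however. We plant one configuration and show that, under \eqref{eq:cond}, the planted graph has relative entropy $o(N)$ with respect to the uniform one.

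The entropy is bounded with the Aizenman--Sims--Starr scheme \cite{ASS} and pinning \cite{Mon}. This combination is due to Coja-Oghlan, Krzakala, Perkins and Zdeborov\'a \cite{CKPZ}, and it was extended to prescribed degrees in \cite{CHL}. Chen, Wang and Zhang \cite{CWZ} recently gave a variational description of the replica symmetric phase of the hard-core model. Those works concern the spins themselves. Here the method is applied to clusters, and we prove the form we need from scratch. The step specific to this setting is that stability reduces each posterior marginal to a single number in $[0,1]$.

The M\'ezard--Parisi formula has lately been proved for several diluted models \cite{OAI,Pan}. It is an infimum over all depths of symmetry breaking, so it does not say when one step is enough. We do not use it.

\subsection*{Organization of the paper}
\begin{itemize}
\item Sections~\ref{sec:frozen} and~\ref{sec:entropy} form the probabilistic part and prove Theorem~\ref{thm:crit}.
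\item Section~\ref{sec:fixed} reduces \eqref{eq:cond} to fixed points of a recursion.
\item Section~\ref{sec:est} collects estimates, and Section~\ref{sec:three} proves Theorem~\ref{thm:main}. Two calculus arguments are deferred to Section~\ref{sec:tech}.
\item The Appendix proves Corollary~\ref{cor:fm}.
\end{itemize}

\section{Frozen configurations}\label{sec:frozen}

In this section and the next, $d$ and a stable $q$ are fixed.

\subsection{Patterns and states}
A \emph{pattern} is a vector $\bx\in\{0,1\}^d$. We regard $x_i$ as the message that a vertex receives along its $i$th half-edge. The message it sends there is $x_i^*=\prod_{j\ne i}(1-x_j)$. The \emph{state} of the half-edge is the pair $(\mathrm{in},\mathrm{out})=(x_i,x_i^*)$, and the reverse of $s=(a,a')$ is $\bar s=(a',a)$. A \emph{frozen configuration} assigns patterns to the vertices so that the two halves of every edge have reverse states.

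Write $q_0=p$ and $q_1=q$, and define a law on patterns by
\[
\mu(\bx)=\zv^{-1}\,\la^{\mathbf 1\{\bx=0\}}\prod_i q_{x_i}.
\]
The definition of $\la$ gives
\begin{equation}\label{eq:z}
z:=1+tp^k=\frac{1-p^k}{p},\qquad \la p^k=qz,\qquad \zv=z\ze .
\end{equation}
Hence, under $\mu$, the state of a half-edge has the law
\[
\nu(a,a')=\ze^{-1}\,q_aq_{a'}\la^{-aa'},
\]
which is invariant under reversal. With $H$ denoting Shannon entropy, we get
\[
\al(q)=\mu(0)+\frac d2\,\nu(1,1),\qquad
\Sigma:=H(\mu)-\frac d2H(\nu)=\Phi-\al(q)\log\la .
\]

Given the state of one half-edge, the law of the other $k$ incoming messages depends only on $\mathrm{out}$. If $\mathrm{out}=1$, they all vanish. If $\mathrm{out}=0$, they are independent Bernoulli$(q)$ variables conditioned not to vanish all together, and exactly one of them is $1$ with probability
\[
\theta=\frac{kqp^{k-1}}{1-p^k}.
\]
Note that $k\theta=k^2\rho^2/\la<1$ by stability.

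Consider the rooted tree in which every vertex has $k$ children and the root has one extra half-edge. Give the root a pattern of law $\mu$. Give each child a pattern of law $\mu$ conditioned on agreeing with its parent along their edge. We call this the \emph{tree process}. Let $(\mathrm{in},\mathrm{out})$ be the state of the extra half-edge, and let $\partial_r$ list the states on the edges between levels $r$ and $r+1$.

\begin{lemma}\label{lem:tree}
The conditional mutual information $I(\mathrm{in};\partial_r\mid\mathrm{out})$ tends to $0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Given $\mathrm{out}$, the messages sent towards the root are independent of $\mathrm{in}$. Together with $\mathrm{in}$, they determine the messages sent away from the root.

Call a vertex \emph{sensitive} if all its siblings send $0$ to their parent. Changing $\mathrm{in}$ can alter the message sent down to $w$ only if $w$ and all its ancestors below the root are sensitive. A vertex that sends $1$ upwards has $k$ sensitive children, each sending $0$. A vertex that sends $0$ has one sensitive child, sending $1$, with probability $\theta$, and none otherwise. So $\partial_r$ is affected with probability $O((k\theta)^{r/2})$.
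\end{proof}

\subsection{The planted graph}
Take $N$ \emph{base vertices} with independent patterns $X=(X_1,\dots,X_N)$ of law $\mu$. Independently, take $m$ links and $j$ stars.
\begin{itemize}
\item A \emph{link} has two ends, with prescribed states $s$ and $\bar s$, where $s$ has law $\nu$.
\item A \emph{star} is a further vertex with a pattern of law $\mu$. Its $d$ ends are prescribed the reverses of the states of its half-edges.
\end{itemize}
Attach all ends to distinct base half-edges in the prescribed states, uniformly among all ways of doing so. Let $G=G(N,m,j)$ record the attachments but not the states. It is a graph whose edges are the links and the ends of the stars. The unused base half-edges are called \emph{cavities}.

Put $m_N=\lfloor(dN-N^{0.9})/2\rfloor$. We will always have $j=O(N^{2/3})$, and the number of cavities will be $C=(1+o(1))N^{0.9}$. Let $A_s$ count the base half-edges in state $s$, and let $C_s$ count the cavities in state $s$. By Hoeffding's inequality,
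\begin{equation}\label{eq:counts}
A_s=dN\nu(s)+O(N^{0.6}),\qquad C_s=C\nu(s)+O(N^{0.6})
\end{equation}
outside an event of probability $\exp(-N^{\Omega(1)})$. In particular the attachment is possible. All entropies and densities below are polynomially bounded in $N$, so the exceptional event can be ignored. The probability of a compatible pair $(X,G)$ is
\begin{equation}\label{eq:joint}
\prod_{\text{all vertices}}\mu(X_v)\prod_{\text{links}}\nu(s)\;\prod_s\frac{C_s!}{A_s!}.
\end{equation}

Explore a bounded neighbourhood of a uniform vertex or a uniform cavity, one edge at a time. With probability $1-o(1)$ we meet no cycle, no star and no further cavity. By \eqref{eq:counts}, the patterns we see follow the rule of the tree process up to $o(1)$ in total variation.

\begin{lemma}\label{lem:indep}
With high probability, $G(N,m_N,0)$ has an independent set of size $(\al(q)-o(1))N$.
\end{lemma}

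\begin{proof}
The vertices with pattern $0$ number $(\mu(0)+o(1))N$. Every neighbour of such a vertex has at least two $1$'s in its pattern. The edges in state $(1,1)$ form a matching of size $(\frac d2\nu(1,1)+o(1))N$. Its vertex set $M$ consists of vertices with exactly one $1$. So it suffices to find an independent subset of $M$ that meets almost every matched pair. This is a 2-SAT problem, and we use the usual argument with autarkies.

Call $S\subseteq M$ \emph{closed} if it is independent and every vertex of $M$ adjacent to $S$ has its partner in $S$. Let $S_1,S_2$ be closed, and let $S$ be obtained from $S_1$ by adding the vertices of $S_2$ that are not adjacent to $S_1$. Then $S$ is independent and meets every pair met by $S_1\cup S_2$. It is also closed. Indeed, let $w\in M$ be adjacent to an added vertex $v$. Its partner lies in $S_2$, and cannot be adjacent to $S_1$, since otherwise $w\in S_1$ and $v$ would not have been added. It therefore suffices to show that almost every $v\in M$ lies in some closed set.

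Start from $\{v\}$, and keep adding the partners of the $M$-neighbours of the current set. Each chosen vertex has $k$ edges in state $(0,0)$, and each of them leads to $M$ with probability $\theta+o(1)$. The limiting branching process has mean offspring $k\theta<1$. So, with probability $1-o(1)$, the exploration stops having revealed a tree, and the resulting set is closed.
\end{proof}

\section{The entropy of the planted configuration}\label{sec:entropy}

Let $\hh(N,m,j)=H\big(X\mid G(N,m,j)\big)$, and let $\Delta=\max_{\Pc_q}\Bc-\Phi\ge0$.

\begin{theorem}\label{thm:entropy}
Along a sequence of even integers $N$ we have
\[
\hh(N,m_N,0)\le(\Sigma+\Delta+o(1))N .
\]
\end{theorem}

\begin{proof}
Let $n=\lfloor N^{2/3}\rfloor$. We will show that
\begin{equation}\label{eq:block}
\hh(N+2n,m_{N+2n},0)-\hh(N,m_N,0)\le 2n(\Sigma+\Delta+o(1)).
\end{equation}
The theorem follows by iterating $N\mapsto N+2n$.

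\emph{Step 1: turning the new vertices into stars.} We claim that
\begin{equation}\label{eq:couple}
\hh(N+2n,m_{N+2n},0)=\hh(N,m_N-dn,2n)+o(n).
\end{equation}
In both models there are $N+2n$ vertices with independent patterns. The patterns of the stars are determined by $X$ and $G$, and the order of the links carries no information. So each side is the entropy of all the patterns given a partial matching of the half-edges. Use the same patterns in both models.

Classify the half-edges by their state and by whether they belong to one of the last $2n$ vertices. Given the number of edges between each two classes, both matchings are uniform. These numbers differ between the models by $O(N^{1/2}+nN^{-0.1})$ in expectation. Choose a common uniform matching with the smaller numbers, and extend it uniformly in each model. The resulting $G,G'$ differ in $O(N^{1/2}+nN^{-0.1})$ edges on average, and an edge can be described with entropy $O(\log N)$. Therefore
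\[
|H(X\mid G)-H(X\mid G')|\le H(G\mid G')+H(G'\mid G)=o(n).
\]

\emph{Step 2: trading links for stars.} Fix a large $K$, and let $T$ be uniform on $\{0,\dots,K-1\}$. Define $\hh^*$ like $\hh$, but condition also on the positions and states of $T$ independent uniform cavities, called \emph{pins}. Then $|\hh-\hh^*|\le K\log4$. By \eqref{eq:couple} and telescoping, it suffices to prove, uniformly in $0\le i<n$, that
\begin{multline}\label{eq:trade}
\hh^*(N,m_N-di-d,2i+2)-\hh^*(N,m_N-di,2i)\\
\le2(\Sigma+\Delta)+\eps_K+o(1),
\end{multline}
where $\eps_K\to0$ as $K\to\infty$.

Both models in \eqref{eq:trade} arise from $G=G(N,m_N-di-d,2i)$ by attaching $2d$ more ends. These come from two stars in the first model and from $d$ links in the second. We may choose the pins among the cavities of $G$, because this changes the law of their positions, and hence the entropies, by $o(1)$. Let $\Oc$ denote $G$ together with the pins.

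Let $\omega$ be the joint law of the states prescribed for the new ends, and let $f=\omega/\nu^{\otimes2d}$. Given $(X,\Oc)$, the new ends land on a tuple $\be$ of distinct cavities with states $\bs$ with probability $C^{-2d}(f(\bs)+o(1))$, by \eqref{eq:counts}. The entropy drops by the mutual information between $X$ and this tuple given $\Oc$, which is
\[
\Eb\,\psi(f(\bs))-\Eb\,\psi\big(\Eb[f(\bs)\mid\Oc,\be]\big)+o(1).
\]
In this formula $\be=(e_1,\dots,e_{2d})$ consists of independent uniform cavities. The first term is $2dH(\nu)-H(\omega)+o(1)$. We have $H(\omega)=2H(\mu)$ for the stars and $H(\omega)=dH(\nu)$ for the links. So the left side of \eqref{eq:trade} equals
\begin{equation}\label{eq:diff}
2\Sigma+\Eb\,\psi\big(\Eb[f_{\rm stars}\mid\Oc,\be]\big)-\Eb\,\psi\big(\Eb[f_{\rm links}\mid\Oc,\be]\big)+o(1).
\end{equation}

\emph{Step 3: the posterior factorizes.} Let $H_l$ be the entropy of the state of a uniform cavity, given its position, $G$ and $l$ pins. The sequence $H_l$ is nonincreasing and lies in $[0,\log4]$. By the chain rule, the expected relative entropy of the law of $\bs$ given $(\Oc,\be)$ with respect to the product of its marginals is
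\[
\Eb\sum_{l=0}^{2d-1}(H_T-H_{T+l})\le\frac{4d^2\log4}{K}.
\]
By Pinsker's inequality, we may replace this law by the product in \eqref{eq:diff}, at a cost $\eps_K$.

\emph{Step 4: only the outgoing message is learnt.} For a uniform cavity $e$ we claim that
\begin{equation}\label{eq:causal}
I(\mathrm{in}_e;\Oc,e\mid\mathrm{out}_e)=o(1).
\end{equation}
Fix $r$, and reveal in addition all patterns outside the ball of radius $r$ around the vertex of $e$. With high probability the ball is a tree with no star, no pin and no other cavity. Changing the patterns inside it keeps $\sum_sA_s$ and $\sum_sC_s$ fixed. By \eqref{eq:counts}, the last product in \eqref{eq:joint} then varies in proportion to $\prod_s\nu(s)^{C_s-A_s}$, up to a factor $1+o(1)$. Hence the posterior weight of the patterns in the ball is asymptotically proportional to
\[
\prod_v\mu(X_v)\prod_{\text{links}}\nu(s)^{-1}.
\]
This is the law of the tree process given $\partial_r$. So the left side of \eqref{eq:causal} is at most $I(\mathrm{in};\partial_r\mid\mathrm{out})+o(1)$, and Lemma~\ref{lem:tree} proves the claim.

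Put
\[
W_i(a)=\frac{\Pb(\mathrm{out}_{e_i}=a\mid\Oc,e_i)}{\nu(0,a)+\nu(1,a)} .
\]
By \eqref{eq:causal}, the posterior probability that $e_i$ has state $(a',a)$ is $\nu(a',a)W_i(a)$, up to $o(1)$ in mean.

\emph{Step 5: evaluation.} Condition on $\Oc$. The $W_i$ are then independent, identically distributed and bounded. By \eqref{eq:counts} they have means $1+o(1)$ with high probability, and we rescale them to have means exactly $1$. Set
\[
Z_{\rm v}=\sum_{\bx}\mu(\bx)\prod_{i=1}^dW_i(x_i),\qquad
Z_{\rm e}=\sum_{a,a'}\nu(a,a')W_1(a)W_2(a').
\]
For independent $Z,Z'$ of mean one we have $\Eb\psi(ZZ')=\Eb\psi(Z)+\Eb\psi(Z')$. So \eqref{eq:diff} is the average over $\Oc$ of $2\Sigma+2\,\Eb\psi(Z_{\rm v})-d\,\Eb\psi(Z_{\rm e})$, up to $\eps_K+o(1)$.

Let $c_i=pW_i(0)+qW_i(1)$ and $Q_i=qW_i(1)/c_i$. The law $\eta$ of $Q_i$, reweighted by $c_i$, belongs to $\Pc_q$. Moreover,
\[
Z_{\rm v}=\frac{c_1\cdots c_d}{\zv}\Big(1+t\prod_i(1-Q_i)\Big),\qquad
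Z_{\rm e}=\frac{c_1c_2}{\ze}(1-\zeta Q_1Q_2).
\]
Since $\Eb[Z_{\rm v}\mid W_1]=\Eb[Z_{\rm e}\mid W_1]$, the terms containing $\log c_i$ cancel, leaving
\[
\Eb\psi(Z_{\rm v})-\frac d2\,\Eb\psi(Z_{\rm e})=\Bc(\eta)-\Phi\le\Delta .
\]
This proves \eqref{eq:trade}, and hence \eqref{eq:block}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Assume \eqref{eq:cond}, so that $\Delta=0$. Let $G=G(N,m_N,0)$, and let $U$ be uniform among the $(dN)!/C!$ ways to attach the ends of $m_N$ links. By \eqref{eq:joint}, \eqref{eq:counts} and Stirling's formula,
\[
H(X,G)=NH(\mu)+m_NH(\nu)+\Eb\sum_s\log\frac{A_s!}{C_s!}=H(U)+N\Sigma+o(N).
\]
The relative entropy of $G$ with respect to $U$ is therefore
\[
H(U)-H(G)=\hh(N,m_N,0)-N\Sigma+o(N).
\]
This is $o(N)$ along the sequence of Theorem~\ref{thm:entropy}.

The graph $U$ is the configuration model with $o(N)$ edges deleted. By Azuma's inequality \cite[Theorem 2.19]{Wor}, its independence ratio exceeds $\alstar_d+\eps$ with probability at most $e^{-cN}$, where $c=c(d,\eps)>0$. The entropy inequality bounds the probability of the same event for $G$ by $(o(N)+\log2)/(cN)=o(1)$. Lemma~\ref{lem:indep} now gives $\al(q)\le\alstar_d$. On the other hand, $\alstar_d\le\alrsb_d\le\al(q)$ by \eqref{eq:1rsb} and criticality.

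For the converse we use the 2-RSB bound \cite{Har}. It states that, for $\la>1$, $0<\beta\le1$ and independent $Q_i$ with any common law on $[0,1]$,
\[
\alstar_d\log\la\le\frac1\beta\bigg(\log\Eb\Big(1+t\prod_{i=1}^d(1-Q_i)\Big)^{\beta}-\frac d2\log\Eb(1-\zeta Q_1Q_2)^\beta\bigg).
\]
For a law $\eta\in\Pc_q$, the right side has value $\Phi$ and derivative $\Bc(\eta)-\Phi$ at $\beta=1$. If $\Bc(\eta)>\Phi$, then a slightly smaller $\beta$ gives $\alstar_d<\al(q)$.
\end{proof}

\section{Fixed points}\label{sec:fixed}

For $\eta\in\Pc_q$ put $P=\prod_{i=1}^k(1-Q_i)$. Let $\Tc\eta$ be the law of $Q'=\la P/(1+tP)$, reweighted by $(1+tP)/z$. By \eqref{eq:z} we have $\Tc\eta\in\Pc_q$.

\begin{lemma}\label{lem:fixed}
The maximum of $\Bc$ on $\Pc_q$ is attained, and every maximizer satisfies $\Tc\eta=\eta$.
\end{lemma}

\begin{proof}
The functional is continuous on a weakly compact set. The signed measure $\delta=\Tc\eta-\eta$ integrates affine functions to zero. We have
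\[
1+tP(1-Q)=(1+tP)(1-\zeta Q'Q),\qquad \zv=z\ze .
\]
It follows that the derivative of $\Bc$ at $\eta$ in the direction $\delta$ is
\[
\frac d{\ze}\iint\psi(1-\zeta QQ')\,d\delta(Q)\,d\delta(Q')
=\frac d{\ze}\sum_{j\ge2}\frac{\zeta^j}{j(j-1)}\Big(\int Q^j\,d\delta\Big)^2 .
\]
This is positive unless $\delta=0$.
\end{proof}

We now change variables. Let $\Qh$ have the size-biased law $Q\,d\eta(Q)/q$, and put
\[
R=\frac{\Qh}{1-\Qh},\qquad \chi_j=\Eb\,\Qh^j .
\]
Let $L,L_1,L_2,\dots$ be independent copies of $-\log(1-Q)$ under the law $(1-Q)\,d\eta(Q)/p$, and let $S_j=L_1+\dots+L_j$. For any $\phi\ge0$ with $\phi(0)=0$,
\begin{equation}\label{eq:dual}
\Eb\,\phi(L)=\rho\,\Eb\,\frac{\phi(\log(1+R))}{R},
\end{equation}
where the fraction is read as $0$ at $R=\infty$. If $\Tc\eta=\eta$, then
\begin{equation}\label{eq:fp}
\Qh\overset{d}{=}\frac{\la e^{-S_k}}{1+te^{-S_k}},\qquad\text{equivalently}\qquad R\overset{d}{=}\frac{\la}{e^{S_k}-1}.
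\end{equation}

Define $Y=d\rho$, $w_j=\frac1{j(j+1)}$ for $j\ge1$, and
\begin{gather*}
\upsilon(Q)=\sum_jw_jQ^j=1+\frac{1-Q}{Q}\log(1-Q),\\
\Xi(\xi)=(1+e^{-\xi})\log(1+e^\xi)-1 .
\end{gather*}
Tilt the first term of $\Bc$ by $\prod_i(1-Q_i)$, and expand the second in a power series. Since $tp^d/\zv=\zeta pq/\ze$, we obtain $\Bc(\eta)=\frac{\zeta pq}{\ze}\big(1+\frac Y2+b(\eta)\big)$, where
\begin{equation}\label{eq:b}
b(\eta)=\Eb\,\Xi(\log t-S_d)-\frac Y2\sum_jw_j\zeta^j\chi_j^2 .
\end{equation}
Finally, put
\[
\La=\log\la,\qquad \ell=\La/t,\qquad u=1-\ell=\upsilon(\zeta),\qquad x=\La-u=\Xi(\log t).
\]
The values of $b$ at $\delta_q$ and at the Bernoulli law are, respectively,
\[
b_0=\Xi(\log(tp^d))-\frac Y2\,\upsilon(\zeta q^2)\qquad\text{and}\qquad b_1=x-\frac{uY}2 .
\]
So $q$ is critical if and only if $b_0=b_1$, and \eqref{eq:cond} says that $b\le b_0$.

\section{Estimates}\label{sec:est}

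\begin{lemma}\label{lem:par}
For $d\ge300$ there is a critical and stable $q$ with $\La>5.38$ and $Y<2\log d$. It satisfies
\[
\rho<0.039,\qquad \ell<0.025,\qquad x>4.4,\qquad 0<b_0<0.02,
\]
and
\begin{equation}\label{eq:Y}
\max\big(\tfrac53\La,\;2\La-2.05\big)\le Y\le\frac{2x}{u}\le2\La-1.72 .
\end{equation}
\end{lemma}

\begin{proof}
Consider any $q$ with $\La\ge5.38$ and $Y\le2\log d$. Then $\la>217$, $\ell<0.025$, $x>4.4$, $\rho<0.0381$ and $Y\rho<0.434$. Also
\[
\frac{2x}u=2\La-2+\frac{2\La\ell}u\le2\La-1.72 .
\]
The number $tp^d=\zeta q(1-p^k)$ lies between $0.99q$ and $q$. For $0<s<1$ we have $s/2-s^2/6\le\Xi(\log s)\le s/2$ and $\upsilon(s)\le s$. Hence $0.48q-0.22q\le b_0\le q/2$, so $0<b_0<0.02$.

At $Y=2\log d$ we have $k\log(1+\rho)\ge Y-\rho-Y\rho/2>Y-0.26$. This gives $\la>e^2d$, that is, $\La>2+Y/2$. Thus $b_1>1>b_0$ at this point.

At $Y=9.04$ we have $\la<\rho(1+\rho)^{d-1}$. For fixed $Y$ the right side decreases in $d>Y^2$, and it is less than $216$ at $d=300$. So at $\La=5.38$ we have $Y>9.04\ge2x/u$, and $b_1<0<b_0$. By continuity, some $q$ in between is critical.

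For this $q$ we have $Y=2(x-b_0)/u$. This gives the upper bound in \eqref{eq:Y}, as well as
\[
Y\ge2\La-2.05+2\La^2e^{-\La}.
\]
The function $\La/3+2\La^2e^{-\La}$ increases for $\La\ge5.38$ and exceeds $2.05$ there, so $Y\ge\frac53\La$. Finally, $k^2\rho^2/\la\le(2\La-1.72)^2e^{-\La}<1$.
\end{proof}

We fix this $q$ for the rest of the paper. For $\eta\in\Pc_q$ put
\[
\bar\chi=\sum_jw_j\chi_j=\Eb\,\upsilon(\Qh),\qquad \si=d\,\Eb L,\qquad v=d\,\Eb L^2 .
\]
By \eqref{eq:dual} we have $\si=Y(1-\bar\chi)$.

\begin{claim}\label{cl:U}
With $c=3/(2\pi^2)$,
\[
\sum_jw_j\zeta^j\chi_j^2\ge u\sum_jw_j\chi_j^2\ge u\Big(\bar\chi^2+\frac{cv^2}{Y^2}\Big).
\]
\end{claim}

\begin{proof}
The weights $w_j$ sum to $1$, and both $\zeta^j$ and $\chi_j^2$ are nonincreasing. So the first inequality is Chebyshev's sum inequality.

Let $\kappa_j=1-\sum_{i<j}1/i$. Expanding $\frac{1-Q}Q\log^2(1-Q)$ in \eqref{eq:dual} gives $v=2Y\sum_jw_j\kappa_j\chi_j$. Summation by parts gives $\sum_jw_j\kappa_j=0$ and $\sum_jw_j\kappa_j^2=\pi^2/6$. The second inequality is now Bessel's inequality for the orthogonal sequences $(1)$ and $(\kappa_j)$.
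\end{proof}

The next bound is proved in Section~\ref{sec:tech}.

\begin{claim}\label{cl:soft}
For all real $\xi$ we have $\Xi(1+\xi)\le\frac54\log(1+e^{4\xi/5})$.
\end{claim}

We will also use the function
\[
g(Q)=\frac12-\frac{1-Q}{1+\sqrt{1-Q}}=\sum_ja_jQ^j,\qquad
\frac{a_j}{w_j}=\frac34\binom{2j-2}{j-1}4^{1-j}.
\]
The ratios $a_j/w_j$ decrease. From $\binom{2i}i4^{-i}\le(\pi i)^{-1/2}$ we get
\begin{equation}\label{eq:a}
\sum_j\frac{a_j^2}{w_j}\le\frac9{16}\Big(\frac12+\frac1{24}+\frac1{12\pi}\Big)<0.32 .
\end{equation}
Lastly, we record three numerical bounds on explicit functions of one variable. The maxima are attained near $\xi=2.03$, $Q=0.57$ and $r=3.4$:
\begin{align}
e^{-\xi/2}\,\Xi(\xi)&<0.521 &&(\xi\in\mathbb R),\label{eq:n1}\\
g(Q)^2\big(1/Q-216/217\big)&<0.21^2 &&(0<Q\le1),\label{eq:n2}\\
1\le(1+1.9/r)\tanh(0.4r)&<1.37 &&(r\ge2.5).\label{eq:n3}
\end{align}

\section{Bounding the functional}\label{sec:three}

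We need $b\le b_0$, with equality at two different laws. Near these two laws we use the fixed point equation, and between them we estimate $b$ directly. Write $y=k\rho$, so that $\frac53\La-0.04\le y\le Y$.

\subsection{Near the point mass}

\begin{lemma}\label{lem:triv}
If $\Tc\eta=\eta\ne\delta_q$, then $b(\eta)<0$ or $\si\le0.62Y$.
\end{lemma}

\begin{proof}
We first show that $\chi_1>1/5$. As $\eta\ne\delta_q$, we have $\chi_1>q$. By \eqref{eq:dual},
\[
\Eb e^{-L}=1-\rho(1-\chi_1)=p+\rho(\chi_1-q).
\]
Jensen's inequality in \eqref{eq:fp} gives
\[
\frac1{\chi_1}-\zeta\ge\frac1{\la\,\Eb e^{-S_k}}\ge\Big(\frac1q-\zeta\Big)e^{-y(\chi_1-q)/p}.
\]
In other words, $F(\chi_1)\ge F(q)$ for $F(s)=\log(1/s-\zeta)+ys/p$. This function is convex on $(0,1/2]$, and
\begin{align*}
F(1/5)-F(q)&=\log(5-\zeta)+y(0.2-0.8\rho)+\La-k\log(1+\rho)\\
&\le1.39+\La-0.8y\le1.43-\La/3<0 .
\end{align*}
Hence $\chi_1>1/5$.

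Now let $\ga=\Eb\,g(\Qh)\ge\frac38\chi_1>0.075$. By \eqref{eq:dual} we have $\Eb e^{-L/2}=1-\rho(\frac12-\ga)$. Combining \eqref{eq:fp} and \eqref{eq:n2}, we get
\[
\ga\le0.21\sqrt\la\;\Eb e^{-S_k/2}\le0.21\exp\big(\La/2-y(\tfrac12-\ga)\big).
\]
If $\ga\le0.18$, then the right side is at most $0.21\exp(2.69-8.926(\frac12-\ga))$, because $y\ge\frac53\La-0.04$ and $\La\ge5.38$. This convex function of $\ga$ is below $0.07$ at $\ga=0.075$ and below $0.178$ at $\ga=0.18$. We conclude that $\ga>0.18$.

Suppose next that $\ga\le1/4$. By \eqref{eq:n1}, Claim~\ref{cl:U}, and the Cauchy--Schwarz inequality with \eqref{eq:a},
\[
b(\eta)\le0.521\exp\big(\La/2-Y(\tfrac12-\ga)\big)-1.52\,Y\ga^2 .
\]
The ratio of the first term to the second is log-convex in $\ga$ and decreasing in $Y$. Replace $Y$ by its lower bound in \eqref{eq:Y}. The ratio then decreases in $\La$: its logarithmic derivative is at most $\frac1{12}-\frac1\La<0$ for $\La<6.15$, and at most $-2/Y$ afterwards. At $\La=5.38$ the ratio is below $0.99$ for $\ga=0.18$ and below $0.96$ for $\ga=1/4$. So $b(\eta)<0$.

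Finally, suppose that $\ga>1/4$. Since $w_j/a_j$ increases, so does $\upsilon'/g'$. Hence $\upsilon\circ g^{-1}$ is increasing and convex. We have $g^{-1}(1/4)=1-(1+\sqrt{17})^2/64$, and $\upsilon$ exceeds $0.38$ at this point. Jensen's inequality gives $\bar\chi>0.38$, that is, $\si<0.62Y$.
\end{proof}

\subsection{Near the Bernoulli law}
Let $\phi(s)=s(s+7)$ and $M=\La+1$. The following inequality is proved in Section~\ref{sec:tech}.

\begin{claim}\label{cl:point}
Let $\La\ge5.38$ and $S\ge0$. Put $R=\la/(e^S-1)$ and $\hat S=\min(S,M)$. Then
\[
(2\La-1.72)\,\frac{\phi\big(\min(\log(1+R),M)\big)}{R}\le\hat S(\hat S+4.05).
\]
\end{claim}

\begin{lemma}\label{lem:perf}
If $\Tc\eta=\eta$ and $\eta$ is not the Bernoulli law, then $\si\ge2.95$.
\end{lemma}

\begin{proof}
Let $\hat L_i=\min(L_i,M)$, $V=\sum_{i\le k}\hat L_i$ and $s=\Eb V$. Then $0<s\le\si$ and $V\ge\min(S_k,M)$. By \eqref{eq:dual}, \eqref{eq:fp}, \eqref{eq:Y} and Claim~\ref{cl:point},
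\[
7s+k\,\Eb\hat L_1^2=k\,\Eb\phi(\hat L_1)\le\Eb V^2+4.05s\le s^2+k\,\Eb\hat L_1^2+4.05s .
\]
Hence $s\ge2.95$.
\end{proof}

\subsection{The intermediate range}

\begin{lemma}\label{lem:mid}
If $2.95\le\si\le0.62Y$, then $b(\eta)<b_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:Y} we have $\si\le1.28x$. Use Claim~\ref{cl:U}, then $b_0=x-uY/2$, and then $Y\le2x/u$. This gives
\begin{align*}
b_0+\frac Y2\sum_jw_j\zeta^j\chi_j^2&\ge x-u\si+\frac{u(\si^2+cv^2)}{2Y}\\
&\ge\frac{(2x-u\si)^2+cu^2v^2}{4x}.
\end{align*}

Let $\xi=x-\ell-S_d$, so that $\log t-S_d\le1+\xi$. The variable $\xi$ has mean $D=x-\ell-\si$ and variance at most $v$. The function $\Xi$ is increasing. The bound in Claim~\ref{cl:soft} equals $\frac\xi2+\frac54\log(2\cosh(0.4\xi))$, and the second summand is concave in $\xi^2$. As in \cite{JJ}, we replace it by its tangent at $\xi^2=r^2$. Choose
\[
r=x-1.9,\qquad \eps=\tfrac54\log(1+e^{-0.8r}),\qquad \tau=\frac xr\tanh(0.4r).
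\]
We obtain
\[
4x\,\Eb\,\Xi(\log t-S_d)\le2xD+2xr+4x\eps+\tau(D^2+v-r^2).
\]

Now $2x-u\si=(x+D)+\ell(1+\si)$. Also $\tau v-cu^2v^2\le K\tau^2$, where $K=\pi^2/(6u^2)<1.731$. Substituting everything into \eqref{eq:b} yields
\begin{multline}\label{eq:mid}
4x\,(b(\eta)-b_0)\le-(x-r)^2+4x\eps-2\ell(1+\si)(x+D)\\
+\big[K\tau^2-(\tau-1)(r^2-D^2)\big].
\end{multline}

The range of $\si$ and $x\ge4.4$ give $|D|\le x-2.95$. Hence $r^2-D^2\ge1.05(2x-4.85)>4.14$. By \eqref{eq:n3} we have $\tau\ge1$ and $K(\tau+1)<4.11$. So the bracket in \eqref{eq:mid} is at most $K$.

The product $(1+\si)(x+D)$ is concave in $\si$. It is at least $4.7x$ both at $\si=2.95$ and at $\si=1.28x$. Also $\ell>(x+1)e^{-x-1}$, because $\La<x+1$. Therefore
\[
4x\,(b(\eta)-b_0)\le-1.879+E_1(x)-E_2(x),
\]
where
\[
E_1(x)=5x\log\big(1+e^{-0.8(x-1.9)}\big),\qquad E_2(x)=9.4\,x(x+1)e^{-x-1}.
\]
Both functions decrease for $x\ge4.4$, and they obey the following bounds.
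\begin{center}
\begin{tabular}{c||c|c|c|c}
range of $x$ & $[4.4,4.5]$ & $[4.5,4.7]$ & $[4.7,5.2]$ & $[5.2,\infty)$\\ \hline
$E_1\le$ & $2.80$ & $2.65$ & $2.38$ & $1.80$\\
$E_2\ge$ & $0.95$ & $0.84$ & $0.61$ & $0$
\end{tabular}
\end{center}
So $E_1-E_2\le1.85$, and $b(\eta)<b_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $q$ from Lemma~\ref{lem:par}, and let $\eta$ maximize $b$. Then $b(\eta)\ge b_0>0$, and $\Tc\eta=\eta$ by Lemma~\ref{lem:fixed}. Suppose that $\eta$ is neither $\delta_q$ nor the Bernoulli law. Lemmas~\ref{lem:triv} and~\ref{lem:perf} give $2.95\le\si\le0.62Y$, and then Lemma~\ref{lem:mid} gives $b(\eta)<b_0$, a contradiction. So the maximum is $b_0=b_1$. Thus \eqref{eq:cond} holds, and Theorem~\ref{thm:crit} applies.
\end{proof}

\section{Technical proofs}\label{sec:tech}

\begin{proof}[Proof of Claim~\ref{cl:soft}]
The left side minus the right side tends to $0$ as $\xi\to\pm\infty$. So it suffices to show that its derivative changes sign only from negative to positive. The derivatives of both sides lie in $(0,1)$, and the logit of the derivative of the right side is $4\xi/5$. It is therefore enough to prove that $\log\frac{\Xi'}{1-\Xi'}$ has slope at least $4/5$.

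We have $\Xi'(\xi)=1-e^{-\xi}s$, where $s=\log(1+e^\xi)$. In terms of $s$, the slope condition becomes
\[
s(e^s-1)+4s^2-10(\cosh s-1)\ge0 .
\]
In the power series of the left side, all terms of degree at least $10$ are nonnegative. The remaining terms add up to
\[
s^3\Big(\frac12-\frac s4+\frac{s^2}{32}\Big)+s^5\Big(\frac1{96}-\frac s{180}+\frac{s^2}{1200}\Big)+s^7\Big(\frac1{1800}-\frac s{20160}+\frac{s^2}{40320}\Big).
\]
None of the three quadratics has positive discriminant.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:point}]
We begin with a concavity property. For $a\ge2$ and $s=\log(1+e^\xi)$,
\begin{equation}\label{eq:conc}
\log\big(s(s+a)\big)\text{ is a concave function of }\xi .
\end{equation}
Indeed, differentiating twice turns this into
\[
s(s+a)(2s+a)\le(e^s-1)(2s^2+2as+a^2),
\]
which follows from $e^s-1\ge s(s+a)/a$. Put $J(R)=\phi(\log(1+R))/R$. The last inequality also shows that $J\le7$.

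\emph{Case 1: $R\le0.4$.} Here $\hat S\ge\La+0.91$. The claim follows from
\[
7(2\La-1.72)\le(\La+0.91)(\La+4.96),
\]
which holds for $\La\ge5.38$.

\emph{Case 2: $S\le0.4$.} The left side of the claim is at most
\[
(2\La-1.72)\,\phi(\La+1)\,e^{-\La}(e^S-1)\le3.56\,(e^S-1).
\]
The function $3.56(e^S-1)-S(S+4.05)$ is convex, vanishes at $0$, and is negative at $0.4$.

\emph{Case 3: $R\ge0.4$ and $S\ge0.4$.} Now $S\le M$, and it suffices to prove that
\begin{equation}\label{eq:JG}
J(R)\le\Gamma:=\frac{S(S+4.05)}{2\La-1.72},\qquad S=\log(1+\la/R).
\end{equation}
For fixed $R$,
\[
\frac{\partial\log\Gamma}{\partial\La}=(1-e^{-S})\Big(\frac1S+\frac1{S+4.05}\Big)-\frac1{\La-0.86}.
\]
The first term decreases in $S$ by \eqref{eq:conc}. Even at $S=\La+1$ it is at least $1.1$ times the second. So $\Gamma$ increases with $\La$, and we may lower $\La$ until either $S=0.4$ or $\La=5.38$. If $S=0.4$, then $\log(1+R)\le M$, and \eqref{eq:JG} follows from Case 2.

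It remains to treat $\La=5.38$ and $0.4\le R\le442$. By \eqref{eq:conc}, both $\log(R^\beta J)$ and $\log(R^\beta\Gamma)$ are concave in $\log R$, for every $\beta$. So $R^\beta J$ is unimodal, and the minimum of $R^\beta\Gamma$ over an interval is attained at an endpoint. The table below completes the proof.
\begin{center}
\begin{tabular}{c||c|c|c|c}
range of $R$ & $\beta$ & $\max R^\beta J$ & attained near & $R^\beta\Gamma$ at the endpoints\\ \hline
$[0.4,2]$ & $1/4$ & $<5.36$ & $1.3$ & $>5.73$, $>5.40$\\
$[2,8]$ & $3/8$ & $<5.86$ & $3.1$ & $>5.89$, $>5.94$\\
$[8,50]$ & $1/2$ & $<7.15$ & $8.1$ & $>7.71$, $>7.50$\\
$[50,442]$ & $3/4$ & $<17.5$ & $327$ & $>19.9$, $>18.9$
\end{tabular}
\end{center}
\end{proof}

\section{Appendix: comparison with the first moment bound}

\begin{proof}[Proof of Corollary~\ref{cor:fm}]
By definition, $\al=\alfm_d$ is the root in $(0,1/2)$ of
\[
-\psi(\al)-\psi(1-\al)+d\big(\psi(1-\al)-\tfrac12\psi(1-2\al)\big).
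\]
The coefficient of $d$ is the minimum over $q$ of $\al\log p-\frac12\log(1-q^2)$. Moreover,
\[
-\psi(\al)-\psi(1-\al)+\al\log(\la p^d)\le\log(1+\la p^d).
\]
Therefore
\[
\alfm_d\,\La\le\log(1+\la p^d)-\frac d2\log(1-q^2).
\]
Take $q$ from Lemma~\ref{lem:par} and subtract $\alstar_d\La=\Phi$. Since $\la p^d\le q$ and $u(1+Y/2)=\La-b_0$, we get
\[
(\alfm_d-\alstar_d)\La\le p^d+\frac{dq^2}{2\la(1-q^2)}\le\frac\rho\la\Big(1+\frac Y2\Big)\le\frac{\rho\La}{u\la}.
\]
From $\la\le\rho e^Y$ and \eqref{eq:Y} we have $\la\rho\ge e^{2\La-Y}\ge e^{1.72}$. Hence $\alfm_d-\alstar_d\le0.184\,\rho^2$, and $\rho<2(\log d)/d$ finishes the proof.
\end{proof}

\end{document}
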